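\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\X}{{\rm X}}
\newcommand{\U}{{\rm U}}
\newcommand{\Sr}{{\rm S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\gr}{\operatorname{gr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
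\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{\Large\bf Primitive ideals of Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the primitive ideals of the Yangian $\Y(\g)$ of an arbitrary
complex simple Lie algebra $\g$. The nonzero ones correspond bijectively to
the tuples of rational functions $Q_i(u)P_i(u+d_i)/P_i(u)$, where $P_i$ and
$Q_i$ are monic polynomials and the degrees of the $Q_i$ define an element of
the coroot lattice. The case $Q_i=1$ is Drinfeld's classification of the
finite-dimensional irreducible representations. We show that every proper
primitive quotient is Noetherian and that its Goldie rank is the dimension of
an irreducible module over a shifted Yangian. We also determine all completely
prime primitive ideals. The starting point is a theorem stating that in every
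irreducible representation with a nonzero kernel the $R$-matrix generators
act by polynomials in the spectral parameter, up to a scalar factor.
\end{abstract}

\section{Introduction}\label{sec:int}

Let $\g$ be a complex simple Lie algebra of rank $\ell$ and let $\Y=\Y(\g)$ be
its Yangian \cite{d:ha}. Drinfeld \cite{d:nr} showed that the
finite-dimensional irreducible $\Y$-modules are labelled by tuples of monic
polynomials $P_1,\dots,P_\ell$. For the orthogonal and symplectic Lie algebras,
Arnaudon, Molev and Ragoucy \cite{amr} established the structure theory of the
Yangian in the $R$-matrix presentation and proved the classification in that
setting. In low ranks they also constructed evaluation homomorphisms onto
$\U(\g)$. These give infinite-dimensional irreducible representations in which
the generator matrix is a scalar multiple of a polynomial. Such homomorphisms
do not exist in general, and one would like to know all the quotients through
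which the Yangian can act irreducibly.

This is the problem of describing the {\it primitive ideals\/} of $\Y$, that
is, the annihilators of its irreducible modules. For enveloping algebras of
semisimple Lie algebras it is the subject of a classical theory; see
Duflo~\cite{du} and Joseph~\cite{j}. That theory rests on central characters
and on the Noetherian property, whereas the Yangian has a trivial center and
infinite Gelfand--Kirillov dimension. Drinfeld's theorem describes the
primitive ideals of finite codimension. Much is also known about the truncated
Yangians of Gerasimov, Kharchev, Lebedev and Oblezin~\cite{gklo} and of
Kamnitzer, Webster, Weekes and Yacobi~\cite{kwwy}, and about their category
$\mathcal O$; see \cite{ktwwy, kllpw, w}, and \cite{vv} for the quantum affine
case. Hernandez and Zhang~\cite{hz} proved that the irreducible modules in
category $\mathcal O$ factor through truncations. We are not aware of an
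earlier description of all primitive ideals of $\Y(\g)$, even for
$\g=\mathfrak{sl}_2$.

In this paper we solve the problem for every $\g$. Let $\Pc$ be the set of
tuples of rational functions $\vp=(\vp_1,\dots,\vp_\ell)$ which can be written
as
\begin{equation}\label{param}
\vp_i(u)=Q_i(u)\,\frac{P_i(u+d_i)}{P_i(u)},\qquad d_i=\frac{(\al_i,\al_i)}2,
\end{equation}
with monic polynomials $P_i$ and $Q_i$, and for which the coweight
$\nu=\sum_i(\deg Q_i)\,\omega_i^\vee$ lies in the coroot lattice. Our main
result, Theorem~\ref{thm:class}, is a bijection $\vp\mapsto I(\vp)$ between
$\Pc$ and the set of nonzero primitive ideals of $\Y$. The ideal $I(\vp)$ is
the annihilator of an explicit weight module, and it has finite codimension
exactly when $\nu=0$. The zero ideal is primitive as well.

The functions \eqref{param} are also the highest weights of the
finite-dimensional irreducible modules $L_\nu(\vp)$ over the shifted Yangian
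$\Y_\nu$. We show in Theorem~\ref{thm:goldie} that the Goldie rank of
$\Y/I(\vp)$ equals $\dim L_\nu(\vp)$. It follows that the nonzero completely
prime primitive ideals are precisely the kernels of the representations by
difference operators found in \cite{gklo}. This is a counterpart, valid in all
types, of M{\oe}glin's theorem for $\mathfrak{gl}_n$ \cite{m}.

The proof has two parts. First, we show that in an irreducible representation
with a nonzero kernel, the matrix obtained by evaluating the universal
$R$-matrix in a fundamental module is a scalar series times a polynomial
(Theorem~\ref{thm:trunc}). No weight decomposition is assumed here. The key is
a relation of discriminant type which holds in every proper quotient of $\Y$.
Second, we examine the Cartan subalgebra of a primitive quotient at a generic
point. There the roots of the polynomial Cartan series are either constants or
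independent variables. The variable roots can be shifted freely, and the
constant ones give rise to a finite-dimensional module over $\Y_\nu$.

Several ideas come from earlier work. The growth estimate in
Lemma~\ref{lem:growth} is a version of a theorem of Biswal and Sierra~\cite{bs}
on current algebras. The appearance of discriminants is suggested by the theory
of symmetric ideals; see Nagpal and Snowden~\cite{ns}. Localization along the
Cartan subalgebra is the method of Futorny and Ovsienko~\cite{fo} and
Webster~\cite{w}. The form of the answer is parallel to Losev's correspondence
between primitive ideals of $\U(\g)$ and finite-dimensional modules over finite
$W$-algebras \cite{lo}; for Goldie ranks in type $A$ see Brundan~\cite{b}.

\section{Definitions and preliminaries}\label{sec:def}

Let $\al_1,\dots,\al_\ell$ be the simple roots of $\g$. Fix an invariant form
whose values on the roots are rational, with $(\al_i,\al_i)>0$, and set
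\[
b_{ij}=(\al_i,\al_j)/2,\qquad d_i=b_{ii},\qquad
c_{ij}=\langle\al_i^\vee,\al_j\rangle=2b_{ij}/d_i .
\]
Rational functions of $u$ are identified with their expansions in $u^{-1}$.
A Laurent series in $u^{-1}$ is {\it monic\/} if its leading coefficient is $1$.

Let $\nu$ be a coweight. The {\it shifted Yangian\/} $\Y_\nu$ is generated by
elements $x^\pm_{i,r}$ with $r\geqslant0$ and by the coefficients of monic
series $h_i(u)$ of degree $\langle\nu,\al_i\rangle$. For a polynomial $f(w)$,
define $x_i^\pm(f)$ by linearity from $x_i^\pm(w^r)=x^\pm_{i,r}$, and let
$h_i(f)$ be the coefficient of $u^{-1}$ in $f(u)h_i(u)$. More generally,
$\langle F\,|\,x^\pm_i(w)x^\pm_j(z)\rangle$ is obtained from a polynomial
$F(w,z)$ by replacing $w^rz^s$ with $x^\pm_{i,r}x^\pm_{j,s}$, and similarly for
longer products. The defining relations state that the coefficients of the
$h_i(u)$ commute, that
\begin{gather}
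[x_i^+(f),x_j^-(g)]=\delta_{ij}\,h_i(fg),\label{pm}\\
h_i(u)\,x_j^\pm(f)=x_j^\pm\Big(f(w)\,\frac{u-w\pm b_{ij}}{u-w\mp b_{ij}}\Big)\,h_i(u),
\label{hx}\\
\langle(w-z\mp b_{ij})F\,|\,x_i^\pm(w)x_j^\pm(z)\rangle
=\langle(w-z\pm b_{ij})F\,|\,x_j^\pm(z)x_i^\pm(w)\rangle,\label{xx}
\end{gather}
and that for $i\ne j$ and $m=1-c_{ij}$ the symmetrization of
\[
[x_i^\pm(f_1),[\dots[x_i^\pm(f_m),x_j^\pm(g)]\dots]]
\]
over $f_1,\dots,f_m$ vanishes.

The {\it Yangian\/} is $\Y=\Y_0$. It contains $\U(\g)$. We write
$h_i(u)=1+\sum_{r\geqslant0}h_{i,r}u^{-r-1}$ and denote by $\Y^0$ the polynomial
algebra generated by the $h_{i,r}$. The elements
$\tilde h_j=h_{j,1}-h_{j,0}^2/2$ satisfy
\begin{equation}\label{shiftr}
[\tilde h_j,x^\pm_{i,r}]=\pm2b_{ij}\,x^\pm_{i,r+1}.
\end{equation}

For a tuple $g=(g_1,\dots,g_\ell)$ of monic series over a commutative algebra,
define the tuple $\La(g)$ by
\begin{equation}\label{La}
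\La_i(g)=\frac{\prod_{j\ne i}\prod_{s=1}^{|c_{ji}|}
g_j\big(u+(|c_{ji}|+1-2s)\,d_j/2\big)}{g_i(u+d_i/2)\,g_i(u-d_i/2)}.
\end{equation}
The map $\La$ is multiplicative. Since the Cartan matrix is invertible, it is
injective, and every tuple of monic series of degrees
$\langle\sum_jn_j\al_j^\vee,\al_i\rangle$ with $n_j\in\ZZ$ equals $\La(g)$ for
some $g$ with $\deg g_j=-n_j$. Following \cite{gklo}, define the series
$a_i(u)\in1+u^{-1}\Y^0[[u^{-1}]]$ by $h_i(u)=\La_i(a)$. Their coefficients
generate $\Y^0$. Put
\[
\rho_{i,c}=\Big(\frac{u-c+b_{ij}}{u-c-b_{ij}}\Big)_{j=1,\dots,\ell}.
\]
Then $\rho_{i,c}=\La(g)$ with $g_i=(u-c-d_i/2)/(u-c+d_i/2)$ and $g_j=1$ for
$j\ne i$. Hence, by \eqref{hx}, the series $a_i(u)$ commutes with $x_j^\pm(f)$
for $j\ne i$, and
\begin{equation}\label{ax}
a_i(u)\,x_i^\pm(f)=x_i^\pm\Big(f(w)\,\frac{u-w\mp d_i/2}{u-w\pm d_i/2}\Big)\,a_i(u).
\end{equation}

We shall use the following known results.

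\medskip\noindent
{\bf (A)} {\it Filtrations\/} \cite{le, fkprw, ir}. The algebra $\Y$ has a basis
of ordered monomials in elements $y_{a,r}$, where $y_a$ runs over a basis of
$\g$ and $r\geqslant0$. The $x^\pm_{i,r}$ and $h_{i,r}$ are among these elements.
If $y_{a,r}$ is given degree $r$, then the associated graded algebra is
$\U(\g[t])$. In particular, the center of $\Y$ is $\CC$. If $y_{a,r}$ is given
degree $r+1$, we get a filtration $F_L\Y$ whose associated graded algebra is the
symmetric algebra $\Sr(\g[t])$. The induced Poisson bracket of $y_at^r$ and
$y_bt^s$ equals $[y_a,y_b]t^{r+s}$ plus products of two or more generators.

\medskip\noindent
{\bf (B)} {\it Coproduct and $R$-matrix\/} \cite{d:ha, gtlw, kn}. The Yangian is
a Hopf algebra with an invertible antipode $S$. The elements of $\g$ are
primitive, and
\begin{equation}\label{cop}
\Delta(\tilde h_j)=\tilde h_j\ot1+1\ot\tilde h_j
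-\sum_{\al>0}(\al_j,\al)\,x_\al^-\ot x_\al^+,
\end{equation}
where the root vectors $x^\pm_\al\in\g$ satisfy $(x_\al^+,x_\al^-)=1$. The series
$\Delta(h_i(u))$ equals $h_i(u)\ot h_i(u)$ plus terms whose first factor has a
negative weight. The shift automorphisms $\tau_c$ depend polynomially on $c$,
fix $\g$, and send $\tilde h_j$ to $\tilde h_j+c\,h_{j,0}$. There is a series
$\mathcal R(u)\in1+u^{-1}(\Y\ot\Y)[[u^{-1}]]$ such that
\[
\mathcal R(u)\,(\tau_u\ot1)\Delta(y)=(\tau_u\ot1)\Delta^{\rm op}(y)\,\mathcal R(u),
\qquad y\in\Y.
\]

\medskip\noindent
{\bf (C)} {\it Finite-dimensional modules\/} \cite{d:nr, bk, hz}. Let
$L_\nu(\vp)$ be the irreducible $\Y_\nu$-module generated by a vector which is
annihilated by all $x^+_{i,r}$ and on which $h_i(u)$ acts by $\vp_i(u)$. It is
finite-dimensional if and only if the $\vp_i$ have the form \eqref{param}.

\medskip
To state the last result, let $\nu=\sum_jn_j\al_j^\vee$ with integers
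$n_j\geqslant0$, and put $n=\sum_jn_j$. Consider variables $z_1,\dots,z_n$, each
with a {\it color\/} $i(a)$, such that $n_j$ of them have color $j$. For
$k\in\ZZ^n$ set
\[
Z_j^k(u)=\prod_{a:\ i(a)=j}(u-z_a-d_jk_a),\qquad \La^k=\La(Z^k).
\]
The component $\La_i^k$ has degree $-\langle\nu,\al_i\rangle$.

\medskip\noindent
{\bf (D)} {\it Difference operators\/} \cite{gklo}. Let $\nu$ be dominant and let
$Q_i$ be monic polynomials of degrees $\langle\nu,\al_i\rangle$. There is a
homomorphism from $\Y$ to the algebra of difference operators in
$z_1,\dots,z_n$, with the steps $d_{i(a)}$, such that
$h_i(u)\mapsto Q_i(u)\La_i^0(u)$. The denominators of the coefficients involve
only factors $z_a-z_b+c$ with $a\ne b$ and $c\in\QQ$. So if $z\in\CC^n$ and
$z_a-z_b\notin\QQ$ for $a\ne b$, then $\Y$ acts on the finitely supported
functions on the orbit of $z$. This module $G(Q,z)$ has a basis indexed by
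$k\in\ZZ^n$, on which $h_i(u)$ acts by the eigenvalues $Q_i\La_i^k$. For $\nu=0$
it is the trivial module.

\section{Non-faithful irreducible representations}\label{sec:trunc}

\subsection{A relation in the proper quotients}

\begin{lem}\label{lem:growth}
Let $I$ be a nonzero ideal of $\Y$. Then the dimension of the image of $F_L\Y$ in
$\Y/I$ is bounded by a polynomial in $L$.
\end{lem}

\begin{proof}
Assume that $I\ne\Y$. For $y\in I$, take its symbol for the filtration $F$, and
keep the monomials of the smallest length. By (A), the resulting elements span
a nonzero bigraded ideal $J$ of $\Sr(\g[t])$ which is stable under the adjoint
action of $\g[t]$. It suffices to bound the Hilbert function of $\Sr(\g[t])/J$.

Choose $m\geqslant1$ with $J_m=J\cap\Sr^m(\g[t])\ne0$. Identify $\Sr^m(\g[t])$ with
the $\mathfrak S_m$-invariants in $\g^{\ot m}[t_1,\dots,t_m]$. This is a finitely
generated module over the ring ${\rm Sym}$ of symmetric polynomials. An element
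$yt^r$ acts by $\sum_jt_j^r\,y^{(j)}$, where $y^{(j)}$ acts in the $j$-th factor.
A vector of maximal weight in $J_m$ is annihilated by $\mathfrak n^+[t]$. Since
the Vandermonde determinant is nonzero, it is annihilated by each $y^{(j)}$ with
$y\in\mathfrak n^+$. So it has the form $p\cdot e^{\ot m}$, where $e$ is a highest
root vector and $p\in{\rm Sym}$. Applying $\h[t]$ we get
${\rm Sym}\cdot p\,e^{\ot m}\subset J_m$.

The $\g[t]$-module generated by this subspace is a ${\rm Sym}$-submodule. After
extending scalars to $\CC(t_1,\dots,t_m)$ it becomes the whole space, because
$\g^{\ot m}$ is an absolutely irreducible $\g^{\oplus m}$-module. Hence
$J_m\supset p'\,\Sr^m(\g[t])$ for some nonzero homogeneous $p'\in{\rm Sym}$.

Let $t_1^{\mu_1}\cdots t_m^{\mu_m}$ be the lexicographically largest monomial of
$p'$, and let $D=\mu_1+1$. Suppose that $r_j-r_{j+1}\geqslant D$ for $j<m$ and that
$r_m\geqslant D$. Then the sequence $r_j-\mu_j$ is strictly decreasing. Applying
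$p'$ to $\prod_jy_{a_j}t^{r_j-\mu_j}$, we express $\prod_jy_{a_j}t^{r_j}$ modulo $J$
through monomials whose decreasing sequences of exponents are lexicographically
smaller. Thus $\Sr(\g[t])/J$ is spanned by the monomials which have no divisor of
this form. The exponents in such a monomial lie in a union of $m$ intervals, each
containing $D$ integers. The number of these monomials of degree at most $L$ does
not exceed $(L+1)^{m+mD\dim\g}$.
\end{proof}

\begin{prop}\label{prop:disc}
Let $I$ be a nonzero ideal of $\Y$. For every $i$ and each choice of sign there
is an integer $m$ such that
\[
\Big\langle F\prod_{a<b}(w_a-w_b\mp d_i)\;\Big|\;x_i^\pm(w_1)\cdots x_i^\pm(w_m)\Big\rangle\in I
\]
for all polynomials $F(w_1,\dots,w_m)$.
\end{prop}

\begin{proof}
Denote this expression by $\mu_m(F)$. By \eqref{xx}, it changes sign when two
adjacent variables of $F$ are exchanged. The space of skew-symmetric polynomials
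of degree at most $L$ in $k$ variables has dimension of order $L^k$, and $\mu_k$
maps it to $F_{L+k(k+1)/2}\Y$. By Lemma~\ref{lem:growth}, for large $k$ there is a
nonzero skew-symmetric polynomial $G$ with $\mu_k(G)\in I$.

By \eqref{hx}, for each $r$ some linear combination of the coefficients of
$\log h_i(u)$ has the commutator $x_i^\pm(w^rf)$ with $x_i^\pm(f)$, for all $f$.
Its commutator with $\mu_k(G)$ is $\mu_k\big((w_1^r+\dots+w_k^r)G\big)$. So
$\mu_k(GF)\in I$ for all symmetric $F$, and hence for all $F$ by skew-symmetry.
Since $I$ is an ideal, we also have $\mu_m(GF)\in I$ for all $m\geqslant k$ and all
$F(w_1,\dots,w_m)$.

Take $m$ greater than the degree of $G$ in each variable. Choose a monomial of
$G$; its exponents are $k$ distinct elements of $\{0,\dots,m-1\}$. Let $F_0$ be a
monomial in $w_{k+1},\dots,w_m$ whose exponents are the remaining elements. The
only monomials of $GF_0$ with distinct exponents come from permutations of the
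chosen one. So the skew-symmetrization of $GF_0$ is a nonzero multiple of the
Vandermonde determinant. Therefore $\mu_m$ sends every skew-symmetric polynomial,
and hence every polynomial, into $I$.
\end{proof}

\subsection{Matrix elements of the $R$-matrix}

Fix $i$, and let $(V,\pi)$ be a fundamental $\Y$-module with the lowest weight
$-\omega_i$. Put
\[
T(u)=(\pi\ot1)\mathcal R(u),\qquad \pi_u=\pi\circ\tau_u,
\]
and write $\Delta_u=(\pi_u\ot1)\Delta$ and
$\Delta_u^{\rm op}=(\pi_u\ot1)\Delta^{\rm op}$. Then
\begin{equation}\label{int}
T(u)\,\Delta_u(y)=\Delta^{\rm op}_u(y)\,T(u).
\end{equation}
For $\xi\in V^*$ and $\eta\in V$ let $T_{\xi,\eta}\in\Y[[u^{-1}]]$ be the matrix
element of $T(u)$. Let $v$ be a lowest weight vector and let $v^*$ be the dual
weight vector. Set $\Theta(u)=T_{v^*,v}$.

\begin{prop}\label{prop:R}
After a shift of $u$ and multiplication of $T(u)$ by a scalar series, we have
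$\Theta(u)=a_i(u)$. The $\Y[u]$-bimodule $\Bc_i\subset\Y((u^{-1}))$ generated by
$a_i(u)$ coincides with the left $\Y[u]$-module generated by the entries of
$T(u)$.
\end{prop}

\begin{proof}
The first statement is essentially known, but we include the calculation. We
have $x_\al^-v=0$ and $v^*x_\al^+=0$. So the $(v^*,v)$ entry of \eqref{int},
together with \eqref{cop}, shows that $\Theta$ commutes with all $\tilde h_j$, and
that
\[
[x^+_{j,0},\Theta]=T_{v^*,\,x^+_{j,0}v},\qquad
[\Theta,x^-_{j,0}]=T_{v^*x^-_{j,0},\,v}.
\]
These vanish for $j\ne i$, and then $\Theta$ commutes with all $x^\pm_{j,r}$ by
\eqref{shiftr}. The weight space of $V$ of weight $-\omega_i+\al_i$ is spanned by
$\eta=x^+_{i,0}v$, and $x^-_{i,0}\eta=d_iv$. Let $2d_ic$ be the difference between
the eigenvalues of $\tilde h_i$ on $\eta$ and on $v$. For $y=\tilde h_i$, the
entries $(v^*,\eta)$ and $(v^*x^-_{i,0},v)$ of \eqref{int} give
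\begin{align*}
[x^+_{i,1},\Theta]&=(u+c)[x^+_{i,0},\Theta]-d_i\,\Theta\,x^+_{i,0},\\
[\Theta,x^-_{i,1}]&=(u+c)[\Theta,x^-_{i,0}]-d_i\,x^-_{i,0}\,\Theta.
\end{align*}
Commuting repeatedly with $\tilde h_i$ we obtain
\[
\Theta\,x_i^\pm(f)=x_i^\pm\Big(f(w)\Big(\frac{u+c-w}{u+c-w+d_i}\Big)^{\pm1}\Big)\,\Theta.
\]
By \eqref{ax}, the series $a_i(u+c+d_i/2)^{-1}\Theta(u)$ is central, and so it is a
scalar series. A shift of $u$ amounts to replacing $\pi$ by a shifted module. This
proves the first statement.

We use Sweedler's notation for the second. The identity
\[
1\ot y=\sum\Delta(y_{(2)})\,(S^{-1}y_{(1)}\ot1)
\]
and \eqref{int} show that $T_{\xi,\eta}\,y$ lies in the left $\Y[u]$-module
generated by the entries of $T(u)$. It remains to show that all entries lie in
$\Bc_i$.

Let $E$ be the space of those $\xi\in V^*$ for which $T_{\xi,v}\in\Bc_i$. We say
that $\xi$ has depth $s$ if it is supported on a weight space $V_{-\omega_i+\beta}$
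with $\beta$ of height $s$. Suppose that $E$ contains all weight vectors of depth
less than $s$. The $(\xi,v)$ entry of \eqref{int} for $y=x^-_{j,0}$ shows that
$Ex^-_{j,0}\subset E$. The same entry for $y=\tilde h_j$ shows that
$\xi\tilde h_j\in E$ whenever $\xi\in E$ has depth $s$, since the vectors
$\xi x_\al^+$ have smaller depth. By \eqref{shiftr}, $E$ contains $\xi x^-_{j,r}$ for
all $j$, $r$ and all $\xi$ of depth $s-1$. These vectors span the part of depth $s$,
as $V$ is irreducible. Thus $E=V^*$ by induction.

Finally, the identity $y\ot1=\sum\Delta(y_{(1)})(1\ot Sy_{(2)})$ gives
\[
T(u)\,(\pi_u(y)v\ot1)=\sum\Delta_u^{\rm op}(y_{(1)})\,T(u)\,(v\ot Sy_{(2)}),
\]
and the right hand side belongs to $V\ot\Bc_i$. Any vector $\pi(y)v$ equals
$\pi_u(\tau_{-u}y)v$, where $\tau_{-u}y\in\Y[u]$. So all entries of $T(u)$ belong to
$\Bc_i$.
\end{proof}

\subsection{Truncation theorem}

\begin{thm}\label{thm:trunc}
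Let $N$ be an irreducible $\Y$-module whose annihilator $I$ is nonzero. Then for
every $i$ there is a monic series $f_i(u)\in\CC((u^{-1}))$ such that
$f_i(u)a_i(u)$ acts on $N$ as a polynomial in $u$. The same holds for all entries
of $f_i(u)T(u)$, where $T(u)$ is the matrix of Proposition~\ref{prop:R}.
\end{thm}

\begin{proof}
The second statement follows from the first by Proposition~\ref{prop:R}.

The module $N$ need not contain eigenvectors for $\Y^0$, so we enlarge it. For a
commutative algebra $R$, the space $\Hom_\CC(R,N)$ is a module over $\Y\ot R$, with
$((y\ot r')\xi)(r)=y\,\xi(r'r)$. Call $\xi$ an {\it eigenvector\/} if there is a
homomorphism $\chi:\Y^0\to R$ such that $\gamma\xi=\chi(\gamma)\xi$ for all
$\gamma\in\Y^0$. Given $\xi$, an index $j$ and a sign $\ve$, define
\[
x_j^\ve(w)\xi\in\Hom_\CC(R[w],N),\qquad
\big(x_j^\ve(w)\xi\big)(rw^s)=x^\ve_{j,s}\,\xi(r).
\]
If $\xi$ is an eigenvector, then so is $x_j^\ve(w)\xi$, by \eqref{hx}. Call $\xi$
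{\it $(j,\ve)$-finite\/} if $x_j^\ve(w)\xi$ is annihilated by a monic polynomial in
$R[w]$.

This property passes to the $R$-multiples of $\xi$, and also to
$x_{j'}^{\ve'}(w')\xi$ for all $j'$ and $\ve'$. Indeed, suppose that $P(w)$
annihilates $x_j^\ve(w)\xi$. Then $x_j^\ve(w)x_{j'}^{\ve'}(w')\xi$ is annihilated by
$(w-w'-\ve b_{jj'})P(w)$ if $\ve=\ve'$, due to \eqref{xx}, and by $(w-w')P(w)$ if
$\ve\ne\ve'$, due to \eqref{pm}.

\begin{lem}\label{lem:finite}
There are an algebra $R$ of countable dimension and a nonzero eigenvector
$\xi\in\Hom_\CC(R,N)$ which is $(j,\ve)$-finite for all $j$ and $\ve$.
\end{lem}

\begin{proof}
Start with $R=\Y^0$ and $\xi(\gamma)=\gamma\zeta$ for a nonzero $\zeta\in N$. Given a
pair $(j,\ve)$, consider the eigenvectors
\[
\xi_k=\prod_{1\leqslant b<a\leqslant k}(w_a-w_b-\ve d_j)\cdot
x_j^\ve(w_k)\cdots x_j^\ve(w_1)\,\xi,\qquad k\geqslant0.
\]
By Proposition~\ref{prop:disc}, they vanish for large $k$. Choose $k$ with
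$\xi_k\ne0$ and $\xi_{k+1}=0$. Then $x_j^\ve(w)\xi_k$ is annihilated by
$\prod_{b=1}^k(w-w_b-\ve d_j)$, so that $\xi_k$ is $(j,\ve)$-finite. Replace $\xi$ by
$\xi_k$ and $R$ by $R[w_1,\dots,w_k]$, and proceed to the next pair. The finiteness
properties already obtained are preserved.
\end{proof}

Fix such an eigenvector $\xi$, with the eigenvalue $\chi$, and put
$\bar a(u)=\chi(a_i(u))$. We claim that for every $y\in\Y$ there is a monic
polynomial $q(u)\in R[u]$ such that
\begin{equation}\label{claim}
q(u)\,\bar a(u)^{-1}a_i(u)\,y\,\xi\quad\text{is a polynomial in $u$.}
\end{equation}
It is enough to take for $y$ a product of generators $x^\ve_{j,r}$. Then $y\xi$ is
the restriction to $R$ of a multiple of
\[
\xi'=x^{\ve_k}_{j_k}(w_k)\cdots x^{\ve_1}_{j_1}(w_1)\,\xi
\]
by a monomial in the $w_s$. By \eqref{ax}, the series $\bar a(u)^{-1}a_i(u)$ acts on
$\xi'$ as a product of factors $(u-w_s\mp d_i/2)/(u-w_s\pm d_i/2)$. Modulo the
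annihilator of $\xi'$, each $w_s$ is integral over $R[w_1,\dots,w_{s-1}]$, and hence
over $R$. So the denominator of this product divides a monic polynomial over $R$
modulo that annihilator. This proves the claim.

By Proposition~\ref{prop:R}, the bimodule $\Bc_i$ is finitely generated as a left
$\Y[u]$-module. Applying \eqref{claim} to its generators, we find a single monic
polynomial $q(u)$ for which \eqref{claim} holds for all $y\in\Y$. Set
$f(u)=q(u)\bar a(u)^{-1}$.

Consider the coefficient of a negative power of $u$ in $f(u)a_i(u)$. Write its image
in $(\Y/I)\ot R$ as a finite sum $\sum_sy_s\ot r_s$ with linearly independent $y_s$.
Then
\[
\sum_sy_s\,y\,\xi(r_sr)=0\qquad\text{for all}\quad y\in\Y,\ r\in R.
\]
Since $N$ has countable dimension, $\End_\Y N=\CC$. By the density theorem, for any
$\lambda\in N^*$ and $\zeta\in N$ there is $y$ such that
$y\,\xi(r_sr)=\lambda(\xi(r_sr))\,\zeta$ for all $s$. Hence
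$\sum_s\lambda(\xi(r_sr))\,y_s=0$, and so $\xi(r_sr)=0$ for all $s$ and $r$. Thus all
$r_s$ belong to the proper ideal $\Ann_R\xi$. A maximal ideal of $R$ containing it
has the residue field $\CC$. The image of $f(u)$ in this field is the required
series $f_i(u)$.
\end{proof}

Given a nonzero primitive ideal $I$, we write $\Ac=\Y/I$ and let $\Ga$ be the image
of $\Y^0$ in $\Ac$. By the theorem, $A_i(u)=f_i(u)a_i(u)$ is a monic polynomial in
$\Ga[u]$. The coefficients of these polynomials generate $\Ga$.

\begin{cor}\label{cor:noeth}
\begin{itemize}
\item[{\rm(i)}] The algebra $\Ac\ot K$ is left and right Noetherian for any field
extension $K$ of $\CC$.
\item[{\rm(ii)}] For any $y\in\Ac$, the bimodule $\Ga y\Ga$ is finitely generated
both as a left and as a right $\Ga$-module.
\item[{\rm(iii)}] In $\Ac$ we have $h_i(u)=p_i(u)\La_i(A)$ for some nonzero
$p_i(u)\in\CC(u)$.
\end{itemize}
\end{cor}

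\begin{proof}
Use the first filtration in (A). For $r\geqslant1$, the coefficient of $u^{-r-1}$ in
$a_i(u)$ has the symbol $H_it^r$ with a nonzero $H_i\in\h$. So $\gr I$ contains
$H_it^r$ for some $r$, and therefore it contains $t^r\g[t]$. Thus $\gr\Ac$ is a
quotient of the enveloping algebra of a finite-dimensional Lie algebra, and (i)
follows.

Replace $a_i$ by $A_i$ in \eqref{ax} and take the coefficient of $u^{-1}$. This gives
\begin{equation}\label{rec}
x_i^\pm\big(f(w)A_i(w\mp d_i/2)\big)=0,
\end{equation}
where the coefficients of $A_i$ are written on the right. There is a similar
relation with the coefficients on the left. So the $\Ga$-bimodule generated by the
$x^\pm_{i,r}$, $r\geqslant0$, is finitely generated on each side. This property is
inherited by sums, products and sub-bimodules, which proves (ii).

The relation in (iii) holds with a scalar series $p_i(u)$. By \eqref{pm} and
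\eqref{rec}, the series $h_i(u)A_i(u-d_i/2)A_i(u+d_i/2)$ is a polynomial. Applying a
character of $\Ga$, we see that $p_i(u)$ is rational.
\end{proof}

\begin{cor}\label{cor:zero}
If one of the series $\psi_i(u)$ is not rational, then the irreducible highest
weight module $L_0(\psi)$ is faithful. In particular, the zero ideal of $\Y$ is
primitive.
\end{cor}

\begin{proof}
This follows from Corollary~\ref{cor:noeth}(iii) applied to the highest vector.
\end{proof}

\section{Weight modules with free parameters}\label{sec:weight}

\subsection{Components of the currents}

Let $K$ be an algebraically closed field containing $\CC$. A module $M$ over $\Y\ot K$
is a {\it weight module\/} if $\Y^0\ot K$ acts on it locally finitely. Then $M$ is
the direct sum of the generalized eigenspaces $M_\psi$, where the {\it weight\/}
$\psi$ is the tuple of eigenvalues of the $h_i(u)$. In this section an eigenvector
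means a nonzero common eigenvector of $\Y^0$ in $M$.

We recall the standard decomposition of the currents; cf.\ \cite{gtl}. Let $E$ be a
finite-dimensional $\Y^0$-stable subspace of $M$. Then $x^\pm_{i,0}E$ lies in another
such subspace $E'$, and by \eqref{shiftr} the operators $x^\pm_{i,r}\in\Hom_K(E,E')$
satisfy a linear recurrence. So the map $f\mapsto x_i^\pm(f)|_E$ vanishes on a nonzero
ideal of $K[w]$. By the Chinese remainder theorem,
\[
x_i^\pm(f)=\sum_{c\in K}x^\pm_{i,c}(f),
\]
where on any given vector the sum is finite and $x^\pm_{i,c}(f)$ depends only on a
finite jet of $f$ at $c$. Thus $x^\pm_{i,c}(f)$ is defined for every rational function
$f$ regular at $c$. By \eqref{pm}, the series $h_i(u)$ acts rationally on $E$.

The defining relations hold componentwise, since finitely many jets can be
interpolated by a polynomial. In particular,
\begin{gather}
x^\pm_{i,c}(f)\,M_\psi\subset M_{\psi\rho_{i,c}^{\pm1}},\label{move}\\
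[x^+_{i,c}(f),x^-_{j,c'}(g)]=\delta_{ij}\,\delta_{cc'}\,\Res_{u=c}f(u)g(u)h_i(u).
\label{pmc}
\end{gather}
Relations \eqref{pm} and \eqref{xx} also give the following rule.

\medskip\noindent
$(*)$ \ If $c-c'\notin\QQ$, then on any given vector the product
$x^\ve_{i,c}(f)\,x^{\ve'}_{j,c'}(g)$ is a sum of products of the form
$x^{\ve'}_{j,c'}(g')\,x^\ve_{i,c}(f')$.

\subsection{Modules of type $z$}

Fix $\nu=\sum_jn_j\al_j^\vee$ with $n_j\geqslant0$, and a colored tuple $z\in K^n$ such
that $z_a-z_b\notin\QQ$ for $a\ne b$. The points of the classes $z_a+\QQ$ will be called
{\it free}, and the other points of $K$ will be called {\it core points}. A weight
module has {\it type\/} $z$ if all its weights have the form $\vp\La^k$ with
$k\in\ZZ^n$, where $\vp$ belongs to a finite set of tuples of complex rational functions
whose zeros and poles are core points. The weight determines both $k$ and $\vp$, and we
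call $\vp$ its {\it core}. Let $M^k$ be the sum of the weight spaces with a given $k$.

Define $\wt\vp\in\h^*$ by
\[
\vp_i(u)=u^{\langle\nu,\al_i\rangle}\big(1+(\wt\vp,\al_i)\,u^{-1}+\cdots\big).
\]
Then $\wt(\vp\rho_{i,c})=\wt\vp+\al_i$. We use the standard partial order on $\h^*$.

Suppose that both $\vp\La^k$ and $\vp\La^k\rho_{i,c}^{\pm1}$ are weights of a module of
type $z$. Compare their zeros and poles in each class modulo $\QQ$, and use the
injectivity of $\La$. If $c$ is a core point, we find that $k$ is unchanged and that the
core is multiplied by $\rho_{i,c}^{\pm1}$. In this case we call $x^\pm_{i,c}(f)$ a
{\it core operator}. If $c\in z_a+\QQ$, we find that
\begin{equation}\label{freec}
i=i(a),\qquad c=z_a+d_ik_a\pm d_i/2,
\end{equation}
the core is unchanged, and $k_a$ is replaced by $k_a\pm1$. For these values of $i$ and $c$
we denote by $e_a^\pm$ the operator $x^\pm_{i,c}(1)$ on $M^k$.

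\begin{lem}\label{lem:free}
The operators $e_a^\pm$ are bijections between the corresponding weight spaces. If $y$ is
an eigenvector, then $e_a^\pm y$ is an eigenvector, the vector $e_a^\mp e_a^\pm y$ is a
multiple of $y$, and $x^\pm_{i,c}(f)y=f(c)\,e_a^\pm y$ for the values \eqref{freec}.
\end{lem}

\begin{proof}
Let $\psi=\vp\La^k$, $c=z_a+d_ik_a+d_i/2$ and $\psi'=\psi\rho_{i,c}$. By \eqref{freec},
the operators $x^-_{i,c}(g)$ vanish on $M_\psi$ and the operators $x^+_{i,c}(f)$ vanish on
$M_{\psi'}$. So by \eqref{pmc}, the operator $\Res_{u=c}h_i(u)$ equals $-e_a^-e_a^+$ on
$M_\psi$ and $e_a^+e_a^-$ on $M_{\psi'}$. Both $\psi_i$ and $\psi_i'$ have a simple pole at
$c$, and hence this operator is invertible on both spaces. This proves bijectivity.

For an eigenvector $y\in M_\psi$ we have
\[
e_a^-\,x^+_{i,c}(f)\,y=-f(c)\,\big(\Res_{u=c}\psi_i(u)\big)\,y.
\]
This gives the last two statements, and then $e_a^+y$ is an eigenvector by \eqref{hx}. The
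argument for $e_a^-$ is the same.
\end{proof}

A {\it highest vector\/} is an eigenvector annihilated by all core operators
$x^+_{i,c}(f)$. Every nonzero module of type $z$ contains one: take any eigenvector whose
core has maximal $\wt\vp$.

\begin{prop}\label{prop:hw}
Let $M$ be a nonzero module of type $z$.
\begin{itemize}
\item[{\rm(i)}] Suppose that $M$ is generated by a highest vector $v$ with the core $\vp$.
Then each space $M_{\vp\La^k}$ is spanned by a single highest vector $v_k$. The space $M^k$
is finite-dimensional, and it is spanned by the products of core operators $x^-_{i,c}(f)$
applied to $v_k$. Every other core $\vp'$ of $M$ satisfies $\wt\vp'<\wt\vp$.
\item[{\rm(ii)}] The module $M$ contains an irreducible submodule.
\item[{\rm(iii)}] An irreducible module of type $z$ is determined up to isomorphism by the
core of its highest vectors, which we call its highest core.
\end{itemize}
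\end{prop}

\begin{proof}
By Lemma~\ref{lem:free} and $(*)$, the operators $e_a^\pm$ and $e_b^{\pm}$ with $a\ne b$
commute on eigenvectors up to nonzero scalars, for any choice of the two signs. So the
vectors obtained from $v$ by these operators span one line $Kv_k$ for each $k$. By $(*)$,
all $v_k$ are highest vectors.

Consider the span of the products of lowering core operators applied to the $v_k$. It is
stable under $\Y^0$ by \eqref{hx}, under the raising core operators by \eqref{pmc}, and under
the components at free points by $(*)$. Hence it equals $M$. The lengths of the nonzero
products are bounded, because there are finitely many cores. So $M^k$ is finite-dimensional,
and (i) follows.

For (ii), choose a highest vector $v\in M$ for which $\wt\vp$ is minimal, and let $L$ be the
submodule it generates. A nonzero submodule of $L$ contains a highest vector. By (i) and
minimality, this vector is a multiple of some $v_k$, and so it generates $L$.

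For (iii), let $v\in L$ and $v'\in L'$ be highest vectors of the same weight in two
irreducible modules. By (i), the submodule of $L\oplus L'$ generated by $(v,v')$ does not
contain $(v,0)$. So it is the graph of an isomorphism.
\end{proof}

\begin{prop}\label{prop:core}
Let $L$ be an irreducible module of type $z$ with the highest core $\vp$. Then $L^0$ is a
module over $\Y_\nu\ot K$ isomorphic to $L_\nu(\vp)\ot K$. Consequently, $\vp\in\Pc$, and
$\dim_KL^k=\dim L_\nu(\vp)$ for all $k$.
\end{prop}

\begin{proof}
The functions $\La_i^0$ are regular and nonzero at the core points. Define operators on $L^0$ by
\[
\hat x_i^+(f)=\sum_cx^+_{i,c}(f/\La_i^0),\qquad
\hat x_i^-(f)=\sum_cx^-_{i,c}(f),\qquad
\hat h_i(u)=h_i(u)/\La_i^0(u),
\]
where the sums are over the core points. The series $\hat h_i(u)$ is monic of degree
$\langle\nu,\al_i\rangle$. We have only changed the functions $f$ by a factor depending on $i$
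and on the sign. Such a change preserves \eqref{hx}, \eqref{xx} and the Serre relations.

Apply $\hat h_i(u)$ to a vector $x^-_{j_1,c_1}(f_1)\cdots x^-_{j_s,c_s}(f_s)\,v_0$. By
\eqref{hx}, the result can have poles only at the poles of $\vp_i$ and at the points
$c_m-b_{ij_m}$. All these are core points. So \eqref{pmc} gives
\[
[\hat x_i^+(f),\hat x_j^-(g)]=\delta_{ij}\sum_{c\in K}\Res_{u=c}f(u)g(u)\hat h_i(u)
=\delta_{ij}\,\hat h_i(fg).
\]
Thus $L^0$ is a module over $\Y_\nu\ot K$. It is generated by $v_0$, which has the highest
weight $\vp$. Any nonzero submodule contains an eigenvector annihilated by all $\hat x_i^+(f)$.
This is a highest vector of $L$, and so it is a multiple of $v_0$ by
Proposition~\ref{prop:hw}(i). Hence $L^0\cong L_\nu(\vp)\ot K$. The remaining statements follow
from (C) and Lemma~\ref{lem:free}.
\end{proof}

\section{Primitive ideals}\label{sec:prim}

\subsection{Classification theorem}

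Let $\vp$ be a tuple of monic complex rational functions of degrees
$\langle\nu,\al_i\rangle$, where $\nu=\sum_jn_j\al_j^\vee$ and $n_j\geqslant0$. Regarding the
$z_a$ as indeterminates, let $\p(\vp)$ be the kernel of the homomorphism
\[
\Y^0\to\CC[z_1,\dots,z_n],\qquad h_i(u)\mapsto\vp_i(u)\La_i^0(u).
\]
Write $\vp=\La(g)$. Then $a_i(u)$ is mapped to $g_i(u)Z_i^0(u)$. So the image is the algebra
$\CC[z]^W$ of invariants of the group $W=\prod_j\mathfrak S_{n_j}$, and $\p(\vp)$ is a prime
ideal of dimension $n$. At the points of its zero set, $a_i(u)$ runs over the products of
$g_i(u)$ with all monic polynomials of degree $n_i$. This set of series determines $g_i$. Hence
$\p(\vp)$ determines both $\nu$ and $\vp$.

\begin{lem}\label{lem:inv}
Let $L$ be an irreducible module of type $z$, over any $K$, and let $I=\Ann_\Y L$. The minimal
prime ideals over $I\cap\Y^0$ are the ideals $\p(\vp')$, where $\vp'$ runs over the cores of $L$.
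In particular, $I\ne0$, and $I$ determines $\nu$ and the highest core of $L$.
\end{lem}

\begin{proof}
The weight spaces of $L$ have bounded dimensions by Proposition~\ref{prop:core}. So the radical
of $I\cap\Y^0$ is the intersection of the kernels of the weights. By Lemma~\ref{lem:free}, each
core occurs with all $k\in\ZZ^n$. A polynomial which vanishes at all points
$(z_a+d_{i(a)}k_a)_a$ is zero. Hence the radical is $\bigcap_{\vp'}\p(\vp')$. These are finitely
many distinct nonzero primes of the same dimension. The highest core is the one with the largest
$\wt\vp'$.
\end{proof}

Now let $\vp\in\Pc$, and write it in the form \eqref{param}. The coweight $\nu$ is dominant and
lies in the coroot lattice, so that all $n_j$ are nonnegative integers. Let $V(P)$ be the
finite-dimensional irreducible $\Y$-module with the highest weight
$\big(P_i(u+d_i)/P_i(u)\big)_i$. By (B), the $\Y$-module
\begin{equation}\label{tensor}
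V(P)\ot G(Q,z)
\end{equation}
has a finite $\Y^0$-stable filtration, on whose quotients $h_i(u)$ acts as $h_i(u)\ot h_i(u)$. So
it is a weight module, and its weights are the products of the weights of the two factors. It has
type $z$ for all $z\in\CC^n$ outside a countable union of hyperplanes. The tuple $\vp$ is one of
its cores, and all other cores have a smaller $\wt$. Take an eigenvector of weight $\vp\La^0$ and
an irreducible quotient $N(\vp,z)$ of the submodule it generates. This is the irreducible module
of type $z$ with the highest core $\vp$.

\begin{thm}\label{thm:class}
The annihilator $I(\vp)$ of $N(\vp,z)$ does not depend on $z$. The map $\vp\mapsto I(\vp)$ is a
bijection between $\Pc$ and the set of nonzero primitive ideals of $\Y$.
\end{thm}

\begin{proof}
The main step is the following lemma.

\begin{lem}\label{lem:generic}
Every nonzero primitive ideal $I$ is the annihilator in $\Y$ of an irreducible module of type $z$
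over $K$, where $z_1,\dots,z_n$ are algebraically independent over $\CC$ and $K$ is an algebraic
closure of $\CC(z_1,\dots,z_n)$.
\end{lem}

\begin{proof}
We use the notation of Corollary~\ref{cor:noeth}. The algebra $\Ac$ is prime and Noetherian. Let
$n$ be the Krull dimension of the finitely generated algebra $\Ga$, and let $\p\subset\Ga$ be a
prime ideal of dimension $n$. Let $K$ be an algebraic closure of the residue field of $\p$, and put
\[
M=\Ac\ot_\Ga K.
\]
This is a module over $\Ac\ot K$ generated by an eigenvector. It is a weight module by
Corollary~\ref{cor:noeth}(ii).

We show first that $M$ is faithful over $\Ac$. Let $J$ be the annihilator of the left $\Ac$-module
$\Ac\ot_\Ga\Ga_\p$. Each element of $J$ is annihilated on the right by some element of
$\Ga\setminus\p$. Since $J$ is a finitely generated left ideal, $Js=0$ for a single
$s\in\Ga\setminus\p$. As $\Ac$ is prime, $J=0$. The ring $\Ga_\p$ is Artinian, and so a power of
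$\Ann_\Ac M$ annihilates $\Ac\ot_\Ga\Ga_\p$. Hence $\Ann_\Ac M=0$.

Next we describe the weights of $M$. A weight is a homomorphism $\chi':\Ga\to K$. Together with
the given homomorphism $\chi:\Ga\to K$, it defines a $K$-point of the support of some bimodule
$\Ga y\Ga$. This support is finite over each of the two copies of $\operatorname{Spec}\Ga$.
Therefore the kernel of $\chi'$ is also a prime ideal of dimension $n$.

List all roots of the polynomials $\chi'(A_i(u))$ as a point of $K^m$, where
$m=\sum_i\deg A_i$. Let $X\subset\CC^m$ be the smallest closed subvariety, defined over $\CC$,
which contains this point. Then $X$ has dimension $n$, and it is an irreducible component of the
preimage of $\operatorname{Spec}\Ga$ in $\CC^m$. So only finitely many varieties $X$ occur as
$\chi'$ varies.

Suppose that some root does not belong to $\CC$. Among the roots of all the $\chi'(A_j)$ in its
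class modulo $\QQ$, choose a largest one. Denote it by $\zeta$, and let it be a root of
$\chi'(A_i)$. Put $c=\zeta+d_i/2$. For $j$ adjacent to $i$ we have $(|c_{ji}|-1)\,d_j<d_i$. So by
the choice of $\zeta$, the numerator in \eqref{La} for $g=\chi'(A)$ does not vanish at $c$, while
the denominator does. By Corollary~\ref{cor:noeth}(iii), the eigenvalue of $h_i(u)$ has a pole at
$c$. Hence, by \eqref{pmc}, some operator $x^+_{i,c}(f)$ or $x^-_{i,c}(f)$ is nonzero on this
weight space.

By \eqref{ax}, the operator $x^\pm_{i,c}(f)$ multiplies the eigenvalue of $A_i(u)$ by
$(u-c\mp d_i/2)/(u-c\pm d_i/2)$, and the result must be a polynomial. For the lower sign this
requires a root at $\zeta+d_i$, which does not exist. Thus $M$ has the weight obtained by
replacing the root $\zeta$ with $\zeta+d_i$.

The new root is again largest in its class, and so we can repeat the argument indefinitely. All
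translates of $X$ by positive multiples of $d_i$ along the coordinate $\zeta$ therefore belong to
a finite set. It follows that $X$ is invariant under all translations along this coordinate. This
means that $\zeta$ is transcendental over the field generated over $\CC$ by the other roots. In
particular, it is the only root in its class.

We conclude that the roots of the $\chi(A_i)$ which lie outside $\CC$ are algebraically
independent. Their number is $n$. Denote them by $z_1,\dots,z_n$, and give $z_a$ the color of the
polynomial to which it belongs. Then $K$ is an algebraic closure of $\CC(z)$. Every weight of $M$
is obtained from $\chi$ by shifting the roots of each $A_i$ by multiples of $d_i$. The complex
roots are determined by $X$, so that they range over a finite set. By
Corollary~\ref{cor:noeth}(iii), the module $M$ has type $z$.

Finally, $M$ is a Noetherian module by Corollary~\ref{cor:noeth}(i). Choose a submodule $M_1$
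which is maximal with the property that $M/M_1$ is faithful over $\Ac$. By
Proposition~\ref{prop:hw}(ii), $M/M_1$ contains an irreducible submodule $L=M_2/M_1$. We have
\[
\Ann_\Ac L\cdot\Ann_\Ac(M/M_2)=0,
\]
and the second factor is nonzero. Since $\Ac$ is prime, $L$ is faithful over $\Ac$.
\end{proof}

Given a nonzero primitive ideal $I$, let $\vp(I)$ be the highest core of the module $L$ provided
by the lemma. It depends only on $I$ by Lemma~\ref{lem:inv}, and it belongs to $\Pc$ by
Proposition~\ref{prop:core}.

Suppose that $\vp(I)=\vp(I')$. Then the two ideals have the same $\nu$, and so we may identify the
corresponding tuples $z$ and fields $K$. The two modules are isomorphic by
Proposition~\ref{prop:hw}(iii), and hence $I=I'$.

Conversely, let $\vp\in\Pc$. The annihilator $I$ of $N(\vp,z)$ is primitive. By
Lemma~\ref{lem:inv}, applied with $K=\CC$, it is nonzero and $\vp(I)=\vp$. Thus $I\mapsto\vp(I)$ is
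a bijection onto $\Pc$, and its inverse takes $\vp$ to the annihilator of $N(\vp,z)$, for any
allowed $z$.
\end{proof}

The image of $\Y^0$ in $\Y/I(\vp)$ has Krull dimension $n$, which is the height of $\nu$. If
$\nu=0$, then $N(\vp,z)=V(P)$. So $I(\vp)$ has finite codimension if and only if $\nu=0$.

\subsection{Goldie ranks}

By Goldie's theorem, the ring of fractions of a prime Noetherian algebra is a ring of
$r\times r$ matrices over a skew field. The number $r$ is the {\it Goldie rank}. It equals $1$ if
and only if the algebra is a domain.

\begin{thm}\label{thm:goldie}
For every $\vp\in\Pc$, the Goldie rank of $\Y/I(\vp)$ equals $\dim L_\nu(\vp)$.
\end{thm}

\begin{proof}
Let $\Ac=\Y/I(\vp)$ and $r=\dim L_\nu(\vp)$. Let $L$ be the module over $K$ provided by
Lemma~\ref{lem:generic}, with the highest vectors $v_k$. We regard $\Ac$ as a subalgebra of
$\End_KL$.

Let $\Sigma$ be the set of elements of $\Ga$ which lie in no minimal prime ideal. By
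Lemma~\ref{lem:inv}, they act invertibly on $L$. They form an Ore set. Indeed, let $s\in\Sigma$,
$y\in\Ac$ and $B=\Ga y\Ga$. The support of the bimodule $B/sB$ has dimension less than $n$. By
Corollary~\ref{cor:noeth}(ii), this bimodule is annihilated on the right by some $s'\in\Sigma$,
and so $ys'\in s\Ac$. The other Ore condition is verified in the same way.

Thus we have the localization $\Ac_\Sigma\subset\End_KL$. Its subalgebra $\Ga_\Sigma$ is Artinian.
The primitive idempotents $e_{\vp'}$ of $\Ga_\Sigma$ are the projections onto the sums of the
weight spaces with a given core $\vp'$. Put $e=e_\vp$. Then $eL=\bigoplus_kKv_k$, and
$e\Ga_\Sigma$ is the field $F=\CC(z)^W$. An element of $F$ acts on $v_k$ by its value at the
shifted point $(z_a+d_{i(a)}k_a)_a$.

We use the following symmetry. Let $\sigma$ be an automorphism of $K$ over $\CC$ which either
fixes $F$ or shifts each $z_a$ by $d_{i(a)}k_a$. The twist of $L$ by $\sigma$ is an irreducible
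module of type $z$ with the highest core $\vp$. By Proposition~\ref{prop:hw}(iii), there is a
$\sigma$-semilinear bijection $L\to L$ which commutes with $\Ac_\Sigma$. In the first case it
preserves the line $Kv_0$. In the second case it maps $Kv_l$ onto $Kv_{l+k}$ for all $l$.

This has two consequences. First, suppose that $y\in e\Ac_\Sigma e$ and $yv_0=\gamma v_0$. Then
$\gamma$ is fixed by all automorphisms of $K$ over $F$, so that $\gamma\in F$. Using the shifts we
find that $y$ coincides with the element $\gamma$ of $e\Ga_\Sigma$. Second, for any
$y\in e\Ac_\Sigma e$, the set of $l\in\ZZ^n$ such that $v_{k+l}$ occurs in $yv_k$ is finite and
independent of $k$. Taking the lexicographically largest $l$, we see that $e\Ac_\Sigma e$ is a
domain.

For $f\in\CC[w]$, the sum of the core components of $x_i^\pm(f)$ equals
\[
X_i^\pm(f)=\sum_{\vp'\ne\vp''}e_{\vp'}\,x_i^\pm(f)\,e_{\vp''}\in\Ac_\Sigma.
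\]
By Propositions~\ref{prop:hw} and \ref{prop:core}, there are products $y_1,\dots,y_r$ of the
operators $X_i^-(f)$, each multiplied by $e$ on the right, such that the vectors $y_sv_0$ form a
basis of $L^0$.

The vectors of $L^0$ annihilated by all $X_i^+(f)$ form a $\Y^0$-stable subspace whose
eigenvectors are highest vectors. So this subspace is $Kv_0$. Hence every nonzero vector of $L^0$
is sent to a nonzero multiple of $v_0$ by some product of the $X_i^+(f)$. We can therefore choose
such products $y'_1,\dots,y'_r$, each multiplied by $e$ on the left, for which the matrix
$(\gamma_{ts})$ defined by $y'_ty_sv_0=\gamma_{ts}v_0$ is invertible.

By the first consequence above, $y'_ty_s=\gamma_{ts}\in F$. Replacing the $y'_t$ by their left
$F$-linear combinations, we may assume that $y'_ty_s=\delta_{ts}\,e$. Then for each $k$ the $r$
vectors $y_sv_k$ are linearly independent, and so they form a basis of $L^k$. The element
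$\sum_sy_sy'_s$ fixes all of them, and hence it equals $1$. Thus the $y_sy'_t$ are matrix units,
and
\[
\Ac_\Sigma\cong{\rm Mat}_r(e\Ac_\Sigma e).
\]
Since $e\Ac_\Sigma e$ is a Noetherian domain, the Goldie rank of $\Ac$ is $r$.
\end{proof}

\begin{cor}\label{cor:cp}
The algebra $\Y/I(\vp)$ is a domain if and only if all $\vp_i$ are polynomials. The nonzero
completely prime primitive ideals of $\Y$ are exactly the kernels of the homomorphisms in
{\rm(D)}, and distinct tuples $Q$ give distinct kernels.
\end{cor}

\begin{proof}
The module $L_\nu(\vp)$ is one-dimensional if and only if all $x^\pm_{i,r}$ act on it by zero. By
\eqref{pm}, this happens exactly when the $\vp_i$ are polynomials. If $\vp=Q$, then $G(Q,z)$ is
irreducible by Lemma~\ref{lem:free}, and so it equals $N(Q,z)$. A difference operator which
annihilates $G(Q,z)$ is zero, since the orbit of $z$ is Zariski dense.
\end{proof}

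\begin{remark}
Let $\g=\mathfrak{sl}_2$ and $d_1=1$. Then $\Pc$ consists of the monic rational functions of even
degree for which one can assign to each pole $c$ its own zero in $c-\ZZ_{>0}$, counting
multiplicities. If $\g$ is not of type $A$, then the smallest nonzero value of $\nu$ is the coroot
of the highest root, and it is a fundamental coweight. So the completely prime primitive ideals
with this $\nu$ form a one-parameter family, given by the root of a single linear polynomial $Q_i$.
\end{remark}

\subsection{Extended Yangians}

Let $\g=\mathfrak o_N$ with $N\geqslant5$, or $\g=\mathfrak{sp}_N$ with $N\geqslant4$. Let $\X(\g)$
be the extended Yangian of \cite{amr}, with its $N\times N$ generator matrix. By
\cite[Theorem~3.1 and Corollary~3.9]{amr}, the algebra $\X(\g)$ is the tensor product of the
Yangian and the center, and the center is freely generated by the coefficients of a series
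$z(u)$. This Yangian is isomorphic to $\Y$ by \cite{grw, jlm}. Up to a central factor and a
normalization of $u$, the generator matrix is the image of $\mathcal R(u)$ in the vector
representation \cite{grw, wen}, which is a fundamental module. The center acts by scalars in every
irreducible representation, since $\X(\g)$ has countable dimension. So our results take the
following form.

\begin{cor}\label{cor:ext}
The primitive ideals of $\X(\g)$ are parameterized by the pairs which consist of a series in
$1+u^{-1}\CC[[u^{-1}]]$, giving the value of $z(u)$, and either the zero ideal of $\Y$ or an
element of $\Pc$. In any irreducible representation of $\X(\g)$, either the subalgebra $\Y$ acts
faithfully, or the generator matrix acts as a scalar series times a polynomial in $u$.\qed
\end{cor}

\end{document}
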